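\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}\newtheorem{definition}{Definition}
\theoremstyle{plain}\newtheorem{lem}{Lemma}\newtheorem{thm}{Theorem}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\K}{\mathbb K}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fs}{\mathfrak s}\newcommand{\fh}{\mathfrak h}\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Deciding the Existence of Hypergeometric Expressions]{Deciding the Existence of Hypergeometric Expressions for D-finite Generating Functions}
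\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study D-finite functions that can be written using algebraic operations,
integration, exponentiation and hypergeometric functions ${}_pF_q$, nested in any
way. Bostan, Chyzak, van Hoeij, Kauers and Pech found such expressions for
19~models of walks in the quarter plane, and asked why they are so frequent.
We prove that the existence of such an expression is decidable, for linear
differential equations of any order over $\Qb(t)$. The proof rests on a
Lüroth-type theorem: apart from arithmetic exceptions, each simple factor of a
hypergeometric equation lives on a unique smallest curve. As a first application,
we exhibit an integer sequence whose generating function is convergent, satisfies
an equation of order two, and has no such expression. This disproves a conjecture
of van Hoeij and Kunwar. As a second application, we show that excursions of the
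simple walk in $\mathbb N^d$ or in $\Z^d$ have a hypergeometric expression if and
only if $d\le3$.
\end{abstract}

\maketitle

\noindent{\bf MSC2020}: Primary 34M15, 33C20, 68W30, 05A15; Secondary 12H05, 14D07.

\section{Introduction}

\paragraph{Context.}
Once a generating function is known to be D-finite, the next task is to solve its
differential equation in terms of known functions. Bostan, Chyzak, van Hoeij,
Kauers and Pech~\cite{BCHKP} did this for the 19 transcendental D-finite models of
small-step walks in the quarter plane. In each case, the generating function is a
sum of iterated integrals of products of algebraic functions and of Gauss
functions ${}_2F_1$ at rational arguments.

The solvers behind such results are incomplete, so that their failure proves
nothing. For Liouvillian solutions, decision procedures were given by
Singer~\cite{Si81} and Kovacic~\cite{Kov}. When hypergeometric functions are
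allowed, their arguments become unknowns, whose degree has to be bounded. This is a
real obstacle: modular equations relate ${}_2F_1(\frac12,\frac12;1;t)$ to the same
function at algebraic arguments of arbitrarily large degree.

Experiments suggested that in order two the solvers should never fail on counting
sequences. The introduction of~\cite{BCHKP} reports on more than a hundred
sequences from the OEIS, and asks for an explanation. Van Hoeij and
Kunwar~\cite[Conj.~1]{HK} conjectured that a series in $\Z[[t]]$ satisfying a
Fuchsian equation of order two is either algebraic, or expressible by a ${}_2F_1$
with algebraic argument and algebraic coefficients. This leaves three problems:
\begin{itemize}
\item[(i)] decide whether a given D-finite function has a hypergeometric expression;
\item[(ii)] settle the conjecture of van Hoeij and Kunwar;
\item[(iii)] determine whether the expressions of~\cite{BCHKP} have analogues in
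higher dimension.
\end{itemize}

\paragraph{Contributions.}
We solve (i) and (ii), and we solve (iii) for excursions of the simple walk. With
$\theta=z\,d/dz$, a \emph{hypergeometric equation} is an equation
\begin{equation}\label{eq:hyp}
(\theta+b_1)\cdots(\theta+b_q)F=z\,(\theta+a_1)\cdots(\theta+a_p)F
\end{equation}
with arbitrary $p,q$ and arbitrary complex parameters. Its solutions include all
the functions ${}_pF_q$ and Meijer's $G$-functions.

\begin{definition}
A \emph{tower} is a chain of differential fields
$\C(t)=K_0\subset\dots\subset K_r$ with constants~$\C$, in which $K_{i+1}$ is
obtained from $K_i$ by adjoining one of the following:
\begin{itemize}
\item the roots of a polynomial over $K_i$;
\item a primitive of an element of $K_i$, or the exponential of such a primitive;
\item the $F^{(j)}(u)$ for all $j$ and all solutions $F$ of a hypergeometric
equation, where the \emph{argument} $u$ lies in $K_i\setminus\C$.
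\end{itemize}
In the last case, $K_{i+1}$ is by definition the Picard--Vessiot extension of the
equation pulled back by~$u$. A function \emph{has a hypergeometric expression} if
the differential field that it generates over $\C(t)$ embeds into a tower.
\end{definition}

Every finite formula built from these operations defines a tower of meromorphic
functions on a small disk. In particular, the formulas of~\cite{BCHKP} are
hypergeometric expressions. Our main result answers~(i).

\begin{thm}\label{thm:main}
If a D-finite function has a hypergeometric expression, then it has one in which
all arguments are algebraic over $\C(t)$. Moreover, there is an algorithm that
decides, given $L\in\Qb(t)\langle\partial_t\rangle$, whether all solutions of $L$
have hypergeometric expressions. If they do, it returns hypergeometric equations
and algebraic arguments such that $L$ becomes solvable by Liouvillian operations
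once the corresponding functions are adjoined. The same holds for a single series
in $\Qb[[t]]$, given by an equation and sufficiently many initial terms.
\end{thm}

The algorithm is theoretical, and we make no claim about its efficiency. However,
its proof provides an obstruction that can be checked by hand
(Theorem~\ref{thm:three}). We use it to answer (ii) in the negative.

\begin{thm}\label{thm:example}
Define $a_0=1$, $a_n=0$ for $n<0$, and
\begin{equation}\label{eq:rec}
n^2a_n=(17n^2-17n+4)\,a_{n-1}-16(3n^2-6n+2)\,a_{n-2}+16(2n-1)(2n-5)\,a_{n-3}.
\end{equation}
Then $f(t)=\sum a_nt^n=1+4t+30t^2+284t^3+\cdots$ converges near $0$ and satisfies a
Fuchsian equation of order two over $\Q(t)$. The series $f(20t)$ has integer
coefficients, and it has no hypergeometric expression.
\end{thm}

The same obstruction applies to (iii). Let $P_d(t)$ count, by length, the walks in
$\Z^d$ with steps $\pm e_1,\dots,\pm e_d$ that start and end at the origin. Let
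$Q_d(t)$ count those that stay in $\mathbb N^d$. Thus $P_d$ is Pólya's lattice
Green function, and $Q_2$ is the excursion series of the first model
of~\cite{BCHKP}. All these series are D-finite.

\begin{thm}\label{thm:walks}
Each of $P_d$ and $Q_d$ has a hypergeometric expression if and only if $d\le3$.
\end{thm}

\paragraph{Methodology.}
The solvable part of a differential Galois group is handled by Liouvillian
operations, so only its simple factors matter. Each of them defines a differential
module over the field of algebraic functions. We first show, by Ax's method of
differential forms~\cite{Ax}, that an expression exists exactly when each of these
modules also comes from a hypergeometric equation (Theorem~\ref{thm:liouville}).

The main step is to show that such a module has a smallest field of definition,
its \emph{core}, unless it comes from an arithmetic Fuchsian group
(Theorem~\ref{thm:core}). We prove that a differential invariant under all
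symmetries of the module forces a core to exist. Invariant differentials are then
obtained from $p$-curvatures if the module is irregular or has an irrational
exponent, and from Hodge filtrations otherwise. This step need not be effective:
once the core exists, the Riemann--Hurwitz formula bounds all degrees. What
remains is a first-order sentence over the reals.

\paragraph{Previous work.}

\medskip\noindent\emph{Algorithms.}
Singer~\cite{Si85} characterized by their Galois groups the equations that can be
solved in terms of arbitrary second-order equations. Algorithms for solutions by
Bessel and other confluent functions appear in~\cite{BL,HY}. For ${}_2F_1$, the
methods of~\cite{FH,HK,IH} restrict the singularities or the argument, or are
heuristic. They already use Riemann--Hurwitz to bound rational arguments. We know
of no earlier decision procedure for arbitrary algebraic arguments, even for
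${}_2F_1$ and equations of order two.

\medskip\noindent\emph{Equations without hypergeometric solutions.}
Dwork conjectured that globally nilpotent equations of order two are solvable by
algebraic functions and ${}_2F_1$. Krammer~\cite{Kra} disproved this. Bouw and
Möller~\cite{BM} gave counterexamples with solutions that are integral over real
quadratic fields. Van Hoeij, van Straten and Zudilin~\cite{HSZ} constructed a
family over $\Q$, which they expect to contradict~\cite[Conj.~1]{HK}; we know of no
earlier proof for a series in $\Z[[t]]$. Fresán, Lam and Qin~\cite{FLQ} proved that
some $G$-functions of order two are not polynomials in algebraic pull-backs of
hypergeometric series; see also~\cite{DR}. The comparison of simple factors by
Goursat's lemma and the use of trace fields occur in~\cite{FLQ}. Trace fields do
not suffice for Theorem~\ref{thm:walks}. Our example is modelled on Mestre's curves
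with real multiplication~\cite{Me} and on the local systems studied by Lam and
Litt~\cite{LL}.

\medskip\noindent\emph{Cores.}
The term comes from the study of correspondences between curves~\cite{Mo,Kri},
where Margulis's arithmeticity criterion gives the analogous dichotomy for
Fuchsian groups. Monodromy groups of hypergeometric equations are usually not
discrete, so that this criterion does not apply to them. The first half of the
proof of Lemma~\ref{lem:diff} follows an idea of Hrushovski and Itai~\cite{HI}.
Theorem~\ref{thm:liouville} is close to the Ax--Schanuel theorem of~\cite{BCFN}.

\medskip
Section~\ref{sec:example} treats the sequence~\eqref{eq:rec}.
Section~\ref{sec:cores}, which does not depend on it, develops the theory.
Theorems~\ref{thm:main} and~\ref{thm:walks} are proved in
Section~\ref{sec:results}.

\section{A Worked Example: An Apéry-like Sequence}\label{sec:example}

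We prove Theorem~\ref{thm:example}, granting Theorems~\ref{thm:liouville}
and~\ref{thm:three} below.

We begin with integrality. Put $D(s)=1-\frac{17}4s+3s^2-s^3$. Because
$(1-s)^2D+\frac s4(5-5s+2s^2)^2=1$, there is an odd series $\alpha$ in $\sqrt s$
such that
\[
\cos5\alpha=(1-s)\sqrt D,\qquad \sin5\alpha=\tfrac12\sqrt s\,(5-5s+2s^2).
\]
Differentiation gives $\alpha'=(1-2s)/(4\sqrt{sD})$. Set
\[
k=\frac{\cos\alpha}{\sqrt D}=\sum k_ns^n,\qquad
g=\frac{\sin\alpha}{\sqrt s}=\sum g_ns^n .
\]
Expanding $e^{i\alpha}=(e^{5i\alpha})^{1/5}$ by the binomial series shows that
$k_n\in\Z[1/10]$. We have
\[
4sg'+2g=(1-2s)k,\qquad 4Dk'+2D'k=-(1-2s)g .
\]
The first equation gives $g_n=(k_n-2k_{n-1})/(4n+2)$. The second then becomes
\[
4nk_n=\frac{17(2n-1)^2-1}{2(2n-1)}k_{n-1}
-\Bigl(12(n-1)-\frac{4(n-1)}{(2n-1)(2n-3)}\Bigr)k_{n-2}
+\frac{8(n-1)(n-2)}{2n-3}k_{n-3}.
\]
Multiplying by $\frac n4\binom{2n}n$ gives~\eqref{eq:rec}. Hence
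$a_n=\binom{2n}nk_n\in\Z[1/10]$. By~\eqref{eq:rec} we also have $n!^2a_n\in\Z$.
Together, these facts give $20^na_n\in\Z$.

Next we study the monodromy. With $P(t)=tD(4t)$, the recurrence is equivalent to
\begin{equation}\label{eq:ode}
(Pf')'=(4-32t+80t^2)f .
\end{equation}
The derivative $D'$ has no real root. So $P$ has four simple roots, of which
exactly two are real: $t_0=0$ and $t_1=s_1/4$, with $0<s_1<1/2$. At each root the
exponents are $0,0$, and the local monodromy is a nontrivial unipotent matrix. At
infinity the exponents are $\frac12,\frac52$. There is no logarithm there, since
$t^{-1/2}+\frac1{16}t^{-3/2}$ satisfies the relations~\eqref{eq:rec} for
$n=\frac52,\frac32,\frac12$. The local monodromy at infinity is therefore $-1$.

For $j=0,1$, let $y_j$ be the solution holomorphic at $t_j$ with $y_j(t_j)=1$,
continued along $(0,t_1)$. Thus $y_0=f$. The pairing
$\langle y,z\rangle=P(yz'-y'z)$ of two solutions is constant. If
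$y=c\,y_j\log(t-t_j)$ modulo holomorphic terms, then
$\langle y_j,y\rangle=cP'(t_j)$. So the local monodromy at $t_j$ is
\[
T_jy=y+\frac{2\pi i\,\langle y_j,y\rangle}{P'(t_j)}\,y_j .
\]
Writing $f\sim c\log(t_1-t)$ at $t_1$, we get $\tr(T_0T_1)=2+4\pi^2c^2P'(t_1)$.

To find $c$, note that $a_n=\binom{2n}nk_n$ means
\[
f(t)=\frac1\pi\int_0^{4t}\frac{\cos\alpha(s)\,ds}{\sqrt{s\,(4t-s)\,D(s)}}
\qquad(0<t<t_1).
\]
On $[0,s_1]$ the function $\alpha$ increases, and $\cos5\alpha$ first vanishes
at~$s_1$. Hence $\alpha(s_1)=\pi/10$, and
$\pi^2c^2=\cos^2(\pi/10)/|s_1D'(s_1)|$. Since $P'(t_1)=s_1D'(s_1)<0$, we obtain
\begin{equation}\label{eq:trace}
\tr(T_0T_1)=2-4\cos^2\frac\pi{10}=-\frac{1+\sqrt5}2 .
\end{equation}
In particular, $T_0$ and $T_1$ generate a Zariski dense subgroup of $SL_2$, and
\eqref{eq:ode} is the minimal equation of~$f$.

Now suppose that $f$ has a hypergeometric expression. Let $\rho$ be the projective
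monodromy representation of~\eqref{eq:ode}. By Theorems~\ref{thm:liouville}
and~\ref{thm:three}, one of the following holds.
\begin{itemize}
\item[(A)] Up to equivalence, only one representation obtained from $\rho$ by an
automorphism of $\C$ is not unitary.
\item[(B)] The representation $\rho$ is the pull-back, by a rational function of
some degree~$e$, of a projective representation $\rho_0$ with three singular points.
\end{itemize}
An automorphism sending $\sqrt5$ to $-\sqrt5$ changes the square
of~\eqref{eq:trace} and preserves unipotent elements. This excludes~(A).

In case (B), let $m_1,m_2,m_3$ be the orders of the local monodromies of $\rho_0$,
with $m_3=\infty$. Those of infinite order are unipotent, since they have a
nontrivial unipotent power. The traces of lifts to $SL_2$ of the image of $\rho_0$
are integer polynomials in the three local traces. They thus lie in
$\Q(e^{i\pi/m})$, where $m$ is the product of the finite~$m_i$.
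By~\eqref{eq:trace}, $5$ divides a finite $m_i$, say~$m_1$.

The local monodromies of $\rho$ are trivial or of infinite order. So each finite
$m_i$ divides all ramification indices above the corresponding point, and hence
divides~$e$. The Riemann--Hurwitz formula (Lemma~\ref{lem:RH}) gives
\[
e\Bigl(1-\frac1{m_1}-\frac1{m_2}\Bigr)\le2 .
\]
If $m_2=2$, then $e\ge10$ and the left-hand side is at least~$3$. Otherwise it is
at least $5(1-\frac15-\frac13)=\frac73$. This contradiction proves
Theorem~\ref{thm:example}.

\section{Smallest Fields of Definition of Differential Modules}\label{sec:cores}

Let $\K$ be an algebraic closure of $\C(t)$. A \emph{function field} is a subfield
$F\ne\C$ of $\K$ that is finitely generated over~$\C$. We identify it with its
smooth projective curve. A \emph{module} over $F$ or $\K$ is a finite-dimensional
vector space with a connection relative to~$\C$; no variable is distinguished. We
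use freely the dictionary between modules and representations of differential
Galois groups, and the density of monodromy for regular modules~\cite{PS}. Galois
groups over an algebraically closed field are connected.

\subsection{Simple factors and cores}

\begin{definition}
An \emph{adjoint module} is a module $\fs$ over $\K$ with a horizontal Lie
bracket, whose solutions form a simple Lie algebra $\fg$ (its \emph{type}), and
whose Galois group is $\Aut(\fg)^\circ$.
\end{definition}

Let $M$ be a module with Galois group $G$ over~$\K$. The simple ideals of the
semisimple quotient of $\Lie G$ define pairwise non-isomorphic adjoint modules,
which are subquotients of $\End M$. We call them the \emph{simple factors} of~$M$.
An adjoint module is \emph{hypergeometric} if it is a simple factor of $u^*H$, for
the module $H$ of some equation~\eqref{eq:hyp} and some $u\in\K\setminus\C$.

The Lie algebra $\fs\cong\operatorname{ad}\fs\subset\End\fs$ is that of the Galois
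group. Hence adjoint modules that are isomorphic as modules are also isomorphic
with their brackets. By Schur's lemma, the bracket-preserving isomorphism is
\emph{unique}. It follows that $\fs$ has at most one model, with its bracket, over
a given function field~$F$. If it has one, we call $F$ a \emph{field of definition}
of~$\fs$.

Let $\Sigma$ be the group of $\C$-automorphisms $\sigma$ of $\K$ such that
$\sigma^*\fs\cong\fs$. By uniqueness, $\Sigma$ acts semilinearly on~$\fs$. By
Galois descent, $F$ is a field of definition if and only if
$\Gal(\K/F)\subset\Sigma$. So the fixed field $\K^\Sigma$ lies in every field of
definition. If $\K^\Sigma\ne\C$, then $\Sigma$ is an open subgroup of
$\Gal(\K/\K^\Sigma)$ with fixed field $\K^\Sigma$, so it is the whole group. In
that case $\K^\Sigma$ is the smallest field of definition, and we call it the
\emph{core} of~$\fs$.

Let $F$ be a field of definition, of genus~$g$. If $\fs$ is regular, let
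$m_x\le\infty$ be the order of the local monodromy of the model at a point~$x$.
Call $x$ \emph{singular} if $m_x>1$, and put
\[
\chi(F)=2g-2+\sum_x\Bigl(1-\frac1{m_x}\Bigr),\qquad h(F)=42\,\chi(F).
\]
If $\fs$ is irregular, let $h(F)$ be the sum of the irregularities of the model at
all points.

\begin{lem}\label{lem:RH}
Let $F'\subset F$ be fields of definition, with $e=[F:F']$. Then $h(F')\ge1$ and
$e\,h(F')\le h(F)$. If $\fs$ is regular and $F$ is rational with at most three
singular points, then so is~$F'$.
\end{lem}

\begin{proof}
In the irregular case, $h(F')$ is a positive integer and $h(F)=e\,h(F')$.

In the regular case, the monodromy group is not virtually abelian. So the orbifold
defined by the $m_x$ is hyperbolic, and $\chi(F')\ge1/42$. A point $y$ above $x$
with ramification index $e_y$ has $1/m_y\le e_y/m_x$. The Riemann--Hurwitz formula
then gives $e\chi(F')\le\chi(F)$.

For the last claim, $F'$ is rational by Lüroth's theorem. Suppose that it has $r$
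singular points. By Riemann--Hurwitz they have at least $e(r-2)+2$ preimages. All
but at most three of these are nonsingular, hence ramified. So there are at most
$(re+3)/2$ preimages. Thus $e(r-4)\le-1$, and $r\le3$.
\end{proof}

\subsection{Expressions and simple factors}

\begin{thm}\label{thm:liouville}
For a module $M$ over $\C(t)$, the following are equivalent:
\begin{itemize}
\item[(a)] $M$ has a full system of solutions in a tower;
\item[(b)] every simple factor of $M$ is hypergeometric;
\item[(c)] $M$ has a full system of solutions in a tower whose arguments are all
algebraic over $\C(t)$.
\end{itemize}
If $M$ is generated by a function $f$, these hold if and only if $f$ has a
hypergeometric expression.
\end{thm}

\begin{proof}
Assume (b), and adjoin the solutions of the modules $u^*H$ involved. The identity
component of the Galois group of $M$ becomes solvable, so that Liouvillian steps
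finish the tower. Hence (b) implies~(c), which implies~(a).

Assume (a), and let $\fs$ be a simple factor, with Galois group~$S$. Replace each
field of the tower by its algebraic closure. Every step replaces the Galois group
of $\fs$ by a normal subgroup. So there is an algebraically closed field $K$ of the
tower over which this group is still~$S$, while it is trivial after the next step.
As $S$ is not solvable, that step adjoins the solutions of some $u^*H$ with
$u\in K\setminus\C$. Let $\K'$ be the algebraic closure of $\C(u)$ in~$K$, and let
$\fh_1,\dots,\fh_k$ be the simple factors of $u^*H$ over~$\K'$. Write $\partial$
for the derivation of~$K$.

\emph{Step 1.} The $\partial$-module $\Omega^1_{K/\C}$, with
$\partial(a\,db)=(\partial a)\,db+a\,d(\partial b)$, has only trivial composition
factors. Indeed, filter it by the subspaces spanned by the $dK_i$. The form $dt$ is
horizontal. If the step from $K_i$ to $K_{i+1}$ adjoins a fundamental matrix $Y$
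with $\partial Y=AY$, then the entries of $Y^{-1}dY$ span the corresponding graded
piece. They are horizontal in it, because $\partial(Y^{-1}dY)=Y^{-1}(dA)Y$. By
duality, $\Der(K/\C)$ with the operator $v\mapsto[\partial,v]$ also has only
trivial composition factors.

\emph{Step 2.} Put $\fl=\fs_K\oplus\fh_{1,K}\oplus\dots\oplus\fh_{k,K}$. Each
summand is pulled back from $\K$ or $\K'$. So $\fl$ has an integrable connection
$\nabla_v$, $v\in\Der(K/\C)$, compatible with the bracket.

Let $G'$ be the Galois group of $(\fl,\nabla_\partial)$. It maps onto~$S$. It acts
faithfully on $\bigoplus\fh_{j,K}$, because the kernel is normal in $S$ and is
killed by the solvable extension that trivializes $u^*H$. The last term of the
derived series of $\Lie G'$ defines a $\nabla_\partial$-stable subalgebra
$\fp\subset\fl$. It satisfies $[\fp,\fp]=\fp$, maps onto $\fs_K$, and injects into
$\bigoplus\fh_{j,K}$.

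We claim that $\fp$ is stable under every $\nabla_v$. Define
$c_v\in\Hom_K(\fp,\fl/\fp)$ by $c_v(x)=\nabla_vx\bmod\fp$. By integrability,
$v\mapsto c_v$ is a morphism of $\partial$-modules. By Step~1, $G'$ acts on its
image through a unipotent group, so $\fp$ acts trivially on it. This means
$c_v([x,y])=[x,c_v(y)]=[c_v(x),y]$ for $x,y\in\fp$. The Leibniz rule now gives
$c_v([x,y])=2c_v([x,y])$. Hence $c_v=0$.

\emph{Step 3.} The summands of $\fl$ are irreducible as integrable connections.
Indeed, a subspace of $\fh_{j,K}$ that is stable under $\Der(K/\K')$ is defined
over~$\K'$, and likewise for $\fs_K$. By Step~2, $\fs_K\cong\fh_{j,K}$ as
integrable connections, for some~$j$.

Suppose that $t$ and $u$ are algebraically independent. Then $\fs_K$ has a nonzero
section that is horizontal for $\Der(K/\K')$, as $\fh_{j,K}$ does. Its coordinates
are algebraic functions of $t$ and~$u$. Specializing $u$ gives a nonzero algebraic
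solution of $\fs$, which is impossible. So $\K'=\K$. The isomorphism is horizontal
for $\Der(K/\K)$, hence defined over~$\K$. This proves~(b).

Finally, let $f$ lie in a tower $K$, and let $E$ be the Picard--Vessiot field of
its minimal equation, taken inside a Picard--Vessiot extension of~$K$. The field
$KE$ arises from $E$ by successive Picard--Vessiot extensions. So each
$\gamma\in\Gal(E/\C(t))$ extends to an embedding of $KE$ into a larger field with
constants~$\C$. The image of $K$ is a tower containing $\gamma f$. Finitely many
$\gamma f$ span the solution space, and a compositum of towers is a tower. This
gives~(a).
\end{proof}

\subsection{Invariant differentials}

Fix an adjoint module $\fs$, with its group~$\Sigma$. An \emph{invariant
differential} is a nonzero element of $(\Omega^1_{\K/\C})^{\otimes k}$, for some
$k\ge1$, that is fixed by~$\Sigma$.

\begin{lem}\label{lem:diff}
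If there is an invariant differential, then $\fs$ has a core.
\end{lem}

\begin{proof}
Write the differential as $\omega^k$. The stabilizer $\Sigma_1$ of the $1$-form
$\omega$ is normal of finite index in~$\Sigma$. It therefore suffices to show that
$\K^{\Sigma_1}\ne\C$.

The form $\omega$ is the pull-back of an invariant form on a generalized
Jacobian~\cite[Chap.~V]{Se}. Divide this group by the largest connected subgroup on
which the form vanishes. We obtain a commutative algebraic group $A$ and a point
$u\in A(\K)$ with $\omega=u^*\omega_A$, where the invariant form $\omega_A$
vanishes on no subgroup of positive dimension.

For $\sigma\in\Sigma_1$, we have $(\sigma u-u)^*\omega_A=0$. If $\omega_A$ vanishes
on a curve, then it vanishes on the subgroup generated by the differences of its
points. Hence $c_\sigma=\sigma u-u$ lies in $A(\C)$. The $c_\sigma$ form a
group~$T$. If $T$ is finite, then $|T|u$ is a nonconstant point fixed by
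$\Sigma_1$, and we are done.

Suppose that $T$ is infinite. The Zariski closure $Z$ of $u$ is a curve stable
under $T$, so it is a coset of a one-dimensional group. Thus $Z$ is an elliptic
curve, $\mathbb G_m$ or $\mathbb G_a$. The group $\Sigma_1$ acts on $E=\C(Z)$ by
the translations in~$T$. The direct sum of the distinct $\Gal(\K/E)$-conjugates of
$\fs$ has no nontrivial automorphism. So it has a unique model $N$ over~$E$, which
is irreducible. As $\Sigma_1$ normalizes $\Gal(\K/E)$, the module $N$ is isomorphic
to its translates by~$T$. Its finite set of singular points in $Z$ is $T$-stable,
hence empty.

If $Z$ is an elliptic curve, the Galois group of $N$ is then abelian, a
contradiction. If $Z=\mathbb G_m$, the finite sets of exponential parts at $0$ and
$\infty$ are stable under infinitely many dilations. They are therefore zero, so
$N$ is regular, and its Galois group is again abelian.

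If $Z=\mathbb G_a$, let $x$ be a coordinate. Translating by $c$ an exponential
part with leading term $\lambda x^r$, $r>1$, changes the coefficient of $x^{r-1}$
by $cr\lambda$. So all slopes at infinity are at most~$1$. After tensoring $N$ with
a suitable $e^{\lambda x}$, one slope is less than~$1$. The irregularity is then
smaller than the rank. Deligne's index formula
$h^0-h^1=\text{rank}-\text{irregularity}$ on the affine
line~\cite[\S2.9]{Ka90} yields a nonzero horizontal section. This contradicts the
irreducibility of~$N$, whose rank is at least~$3$.
\end{proof}

\begin{lem}\label{lem:pcurv}
If $\fs$ is irregular or has an irrational exponent, then there is an invariant
differential.
\end{lem}

\begin{proof}
Extend a model of $\fs$ to a vector bundle $\mathcal M$ on its projective
curve~$C$, with $\nabla\colon\mathcal M\to\mathcal M\otimes\Omega^1_C(\Delta)$ for
an effective divisor~$\Delta$. The space
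\[
\mathcal Q=\bigoplus_{k=1}^{\dim\fs}H^0\bigl(C,\Omega^1_C(\Delta)^{\otimes k}\bigr)
\]
has finite dimension. So its $\Sigma$-fixed subspace is the fixed subspace of
finitely many $\sigma_i\in\Sigma$. Each $\sigma_i$ gives two finite maps
$\pi_i,\pi_i'\colon Y_i\to C$ and a rational isomorphism between the two pull-backs
of $(\mathcal M,\nabla)$. We must show that the linear map
$(\pi_i^*-\pi_i'^*)_i$ on $\mathcal Q$ has a nonzero kernel.

Define all these data over a finitely generated ring $R\subset\C$. After
localizing $R$, we may assume that they have good reduction modulo every maximal
ideal. We may also assume that the maps stay separable, and that forming
$\mathcal Q$ and the kernel commutes with reduction. A connection whose reductions
all have nilpotent $p$-curvature is regular with rational
exponents~\cite[Thm.~13.0]{Ka70}. So we may reduce modulo a maximal ideal where the
$p$-curvature is not nilpotent.

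If a local vector field $v$ vanishes on $\Delta$, then so does~$v^p$. Thus
$\psi(v)=\nabla_v^p-\nabla_{v^p}$ is an endomorphism of $\mathcal M$, and it is
$p$-linear in~$v$. It commutes with $\nabla_v$, so the coefficients of its
characteristic polynomial are $p$th powers. Their $p$th roots define a nonzero
element of the reduction of~$\mathcal Q$. This construction commutes with separable
pull-backs and with isomorphisms. The element therefore lies in the kernel.
\end{proof}

The next lemma restates the classical invariant theory of linear differential
equations~\cite{Wi}.

\begin{lem}\label{lem:line}
Let $W$ be a module of rank $m\ge2$ over $\K$, with a compatible semilinear action
of $\Sigma$, and generated by a $\Sigma$-stable line. If there is no invariant
differential, then the Galois group of $W$ is a quotient of a subgroup of~$GL_2$.
\end{lem}

\begin{proof}
Choose a generator $w$ of the line and $z\in\K\setminus\C$. Let $L$ be the monic
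operator of order $m$ in $d/dz$ that annihilates~$w$. There is a unique monic
operator $L_2$ of order two such that $L-\Sym^{m-1}L_2$ has order at most $m-3$:
the two subleading coefficients of $L$ determine those of $L_2$ in turn. Symmetric
powers are preserved by changes of variable and by conjugation by elements of
$\K^\times$. By uniqueness, this decomposition of $L$ is compatible with changes of
$z$ and~$w$.

Suppose that the difference is nonzero, with leading term $c\,(d/dz)^{m-k}$. Then
$c\,(dz)^k$ does not depend on $z$ or $w$, so it is an invariant differential.
Hence $L=\Sym^{m-1}L_2$.
\end{proof}

\subsection{Existence of cores}

Let $\fs$ be regular. Applying an automorphism of $\C$ to the monodromy matrices
of a model gives, by the Riemann--Hilbert correspondence, another adjoint module.
We call it a \emph{companion} of~$\fs$. Membership in $\Sigma$ says that two
pull-backs of a local system are isomorphic. So all companions have the same
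group~$\Sigma$.

We say that $\fs$ is \emph{of Hodge type} if it has rational exponents and a model
with the following two properties. Its monodromy traces are integers of a number
field. The local systems of all its companions underlie polarizable complex
variations of Hodge structure.

We use the following facts on such variations over an algebraic curve
(\cite[\S1]{De}, \cite{Sch}). A variation is a direct sum of terms
$V_i\otimes W_i$, where the $V_i$ are variations on distinct irreducible local
systems and the $W_i$ are constant. The variation on an irreducible local system
is unique up to a shift of indices. When the exponents are rational, the Hodge
filtration is algebraic. Consequently, \emph{the smallest nonzero step of the Hodge
filtration of an adjoint module is $\Sigma$-stable}. It is a proper subspace if the
monodromy is not unitary.

For a Fuchsian group $\Gamma\subset PSL_2(\R)$ of finite covolume, let $E_\Gamma$
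be its field of automorphic functions. The \emph{uniformizing module} over
$E_\Gamma$ is the regular module with monodromy
$\Gamma\subset\Aut(\mathfrak{sl}_2)$. For this module, $2\pi\chi(E_\Gamma)$ is the
covolume of~$\Gamma$.

\begin{definition}
The module $\fs$ is \emph{arithmetic} if it has type $\mathfrak{sl}_2$, if exactly
one of its companions is not unitary, and if that companion is the uniformizing
module of an arithmetic group $\Gamma$, for some embedding $E_\Gamma\subset\K$.
\end{definition}

\begin{thm}\label{thm:core}
Let $\fs$ be an adjoint module that is irregular, or has an irrational exponent, or
is of Hodge type. Then $\fs$ has a core or is arithmetic.
\end{thm}

\begin{proof}
The first two cases follow from Lemmas~\ref{lem:diff} and~\ref{lem:pcurv}. Let
$\fs$ be of Hodge type, without a core, and with Galois group~$S$. By
Lemma~\ref{lem:diff}, there is no invariant differential.

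Let $\fs_1,\dots,\fs_k$ be the distinct non-unitary companions. We have $k\ge1$.
Otherwise the traces would be integers of a number field with bounded conjugates,
and would take finitely many values, contrary to Zariski density. Let
$\Phi_i\subset\fs_i$ be the smallest nonzero Hodge step. Let $W$ be the module
generated by the $\Sigma$-stable line
\[
\bigotimes_i\det\Phi_i\ \subset\ \bigotimes_i\textstyle\bigwedge^{\dim\Phi_i}\fs_i .
\]
By Goursat's lemma, the Galois group of $\bigoplus\fs_i$ is~$S^k$. If its $i$th
factor acted trivially on~$W$, then $\operatorname{ad}\fs_i$ would kill
$\det\Phi_i$, and $\Phi_i$ would be a nonzero proper ideal. So $S^k$ acts
faithfully on~$W$. Lemma~\ref{lem:line} forces $k=1$ and $S=PGL_2$.

The variation on $\fs_1\cong\operatorname{ad}\fs_1\subset\End\fs_1$ is real, of
weight zero, and compatible with the bracket. By transversality, its types are
$(1,-1),(0,0),(-1,1)$. So the monodromy group $\Gamma$ lies in $PSL_2(\R)$, and the
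Hodge line defines a nonconstant equivariant holomorphic map to the upper
half-plane~$\mathbb H$.

Every other embedding of the field of adjoint traces gives a companion that is not
isomorphic to $\fs_1$, and is therefore unitary. The traces are also integral.
Hence the subgroup $\Gamma^{(2)}$ generated by squares lies in the norm-one group
of an order in a quaternion algebra over a totally real field, split at exactly one
real place~\cite[\S8.3]{MR}. In particular, $\Gamma$ is discrete.

We thus have a nonconstant holomorphic map from an algebraic curve to
$\Gamma\backslash\mathbb H$. If the covolume were infinite, the target would carry
a nonconstant bounded holomorphic function, which is impossible. So $\Gamma$ is an
arithmetic lattice. The map extends to the compactifications, and $\fs_1$ is the
pull-back of the uniformizing module.
\end{proof}

\subsection{The case of hypergeometric modules}

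We recall the structure of the module $H$ of~\eqref{eq:hyp}, of order
$n=\max(p,q)$, from~\cite{BH} and~\cite[Chap.~3]{Ka90}. If $p=q$, it is regular,
with singularities in $\{0,1,\infty\}$ and with a pseudo-reflection as monodromy
at~$1$ when irreducible. If $p\ne q$, it is smooth on $\mathbb G_m$, with one
irregular point, of slopes at most~$1$. Its composition factors are hypergeometric
or of rank one. If irreducible, it depends only on the parameters modulo~$\Z$.

An irreducible $H$ that has a simple factor is of one of two kinds. Either it is
induced, through $z\mapsto cz^e$, from a hypergeometric module of smaller order. Or
the derived group of the identity component of its Galois group acts irreducibly.
In the second case this group is $SL_n$, $Sp_n$ or $SO_n$, apart from exceptions
with $p\ne q$ and $n\le9$~\cite[Thms.~3.5.8 and~3.6]{Ka90}.

\begin{lem}\label{lem:hyp}
A hypergeometric adjoint module $\fs$ is a simple factor of some $u^*H$, where $H$
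is irreducible, of order $n\le\max(9,\dim\fs)$, and has parameters with real parts
in $[0,1)$. Moreover, $\fs$ has a field of definition $F_2\supset\C(u)$ with
$[F_2:\C(u)]\le3$ and $h(F_2)\le42n^2$. If $\fs$ is regular, then $F_2$ is rational
with at most three singular points. If in addition the exponents of $\fs$ are
rational, then $\fs$ is of Hodge type.
\end{lem}

\begin{proof}
Take $H$ of minimal order. Then $H$ is irreducible and of the second kind, which
bounds~$n$. It has at most three simple factors. Let $F_2$ be the fixed field of
the stabilizer of $\fs$ in $\Gal(\K/\C(u))$. It is unramified where $u^*H$ is
nonsingular.

If $p\ne q$, the model of $\fs$ lives on an unramified cover of $\mathbb G_m$. Its
monodromy is cyclic, so $\fs$ is irregular, and $h(F_2)\le3n^2$.

If $p=q$, then $F_2=\C(u)$ unless the group is $SO_4$. In that case the
pseudo-reflection normalizes $SO_4$. So it is an orthogonal reflection, and it
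exchanges the two simple factors. Thus $F_2$ is quadratic, and is ramified at $1$
and at exactly one of $0,\infty$. The model is singular only at the three points
above $0$ and~$\infty$. In both cases $h(F_2)\le42$.

Finally, let $\fs$ be regular with rational exponents. Then so are all simple
factors of $H$, since they are conjugate, and so is $\End H$. Hence $a_i-a_j$,
$b_i-b_j$ and $\sum a_i-\sum b_j$ are rational. After twisting by a power of $z$,
all parameters are rational. The monodromy of $H$ is then defined over the integers
of a cyclotomic field, and its Galois conjugates are again hypergeometric with
rational parameters~\cite{BH}. All of them underlie polarizable
variations~\cite{Fe}. These properties pass to the summand $\fs$ of $\End H$.
\end{proof}

Combining Theorem~\ref{thm:core} with Lemmas~\ref{lem:hyp} and~\ref{lem:RH} gives
the obstruction used in Section~\ref{sec:example}.

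\begin{thm}\label{thm:three}
A hypergeometric adjoint module is arithmetic or has a core. If it is regular and
has a core, then the core is a rational function field with at most three singular
points.
\end{thm}

\section{Results}\label{sec:results}

\subsection{Bounding the arguments}

Call a module $N$ over $\Qb(t)$ a \emph{block} if it is irreducible and if, as a
representation of its Galois group, it is isomorphic to the Lie algebra of that
group, this Lie algebra being semisimple. Over~$\K$, a block is the direct sum of
the distinct conjugates of an adjoint module.

\begin{lem}\label{lem:bound}
Given a block $N$, one can compute an integer $B$ with the following property. If a
simple factor $\fs$ of $N$ is hypergeometric, then $u$ in Lemma~\ref{lem:hyp} can
be chosen so that $\C(t,u)$ has degree at most $B$ over both $\C(t)$ and~$\C(u)$.
\end{lem}

\begin{proof}
Let $F_1$ be the fixed field of the stabilizer of $\fs$ in $\Gal(\K/\C(t))$. It has
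degree at most $\rk N$ over $\C(t)$, and it is unramified outside the singularities
of~$N$. We can thus compute bounds for its genus, for its number of singular
points, and for $h(F_1)$. Let $u$ and $F_2$ be as in Lemma~\ref{lem:hyp}. For
$\sigma\in\Sigma$, we may replace $(u,F_2)$ by $(\sigma u,\sigma F_2)$. So it
suffices to bound the degrees of $F_1\cdot\sigma F_2$ over $F_1$ and over
$\sigma F_2$, for one such~$\sigma$.

If $\fs$ has a core, then it lies in both $F_1$ and~$F_2$. By Lemma~\ref{lem:RH},
we have $[F_1F_2:F_1]\le h(F_2)$ and $[F_1F_2:F_2]\le h(F_1)$.

Otherwise $\fs$ is arithmetic. Replace it by its non-unitary companion, which does
not change~$\Sigma$. The monodromy groups $\Gamma_1,\Gamma_2$ of its models over
$F_1,F_2$ are commensurable with an arithmetic lattice. The Hodge line is
$\Sigma$-stable, so it is defined over each~$F_i$. The period map is therefore
$\Gamma_i$-equivariant. Since $\Gamma_i$ preserves the limit set
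$\mathbb P^1(\R)$ and the period map takes values in $\mathbb H$, we get
$\Gamma_i\subset PSL_2(\R)$. We also get subfields of definition
$E_{\Gamma_i}\subset F_i$. By Lemma~\ref{lem:RH}, $[F_i:E_{\Gamma_i}]\le h(F_i)$,
and $\Gamma_2$ is a triangle group.

There are only finitely many arithmetic triangle groups up to conjugacy~\cite{Ta}.
The quaternion algebra of each has finitely many conjugacy classes of maximal
orders, even under elements of positive norm. Hence there is an absolute constant
$c_0$ with the following property. For each maximal order of the algebra of
$\Gamma_2$, with norm-one group $\Lambda\subset PSL_2(\R)$, there is an element
$\gamma\in PSL_2(\R)$ commensurating $\Gamma_2$ such that
\[
[\Lambda:\Lambda\cap\gamma\Gamma_2\gamma^{-1}]\le c_0 .
\]

The group $\Gamma_1^{(2)}$ lies in such a $\Lambda$~\cite[\S8.3]{MR}. Its index in
$\Gamma_1$ is at most $2^r$, where the number $r$ of generators of $\Gamma_1$ is
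bounded by the genus and the number of singular points of~$F_1$. So
$\Gamma_1\cap\gamma\Gamma_2\gamma^{-1}$ has index $m\le2^rc_0$ in~$\Gamma_1$.
Comparing covolumes, its index in $\gamma\Gamma_2\gamma^{-1}$ is at most
$m\,h(F_1)$.

The element $\gamma$ acts on the union of the fields $E_\Gamma$ in the
commensurability class, and it preserves the uniformizing module. This action
extends to an element $\sigma\in\Sigma$ with
$\sigma E_{\Gamma_2}=E_{\gamma\Gamma_2\gamma^{-1}}$. Then
\[
[F_1\cdot\sigma F_2:F_1]\le m\,h(F_2),\qquad
[F_1\cdot\sigma F_2:\sigma F_2]\le m\,h(F_1)^2 .\qedhere
\]
\end{proof}

The constant $c_0$ depends only on Takeuchi's finite list, and it is built into the
algorithm. We have not computed its value.

\subsection{The decision procedure}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is contained in Theorem~\ref{thm:liouville}. For a single
series, that theorem lets us pass to its minimal operator, which is
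computable~\cite{BRS}. It remains to treat the module $M$ of an operator~$L$.

Compute the composition factors of $\End M$ over $\Qb(t)$~\cite[Chap.~4]{PS}, and
their Galois groups~\cite{CS,Hr}. Keep those that are blocks. Their simple factors
are exactly those of~$M$. Conjugates of a hypergeometric adjoint module are
hypergeometric. So, by Theorem~\ref{thm:liouville}, we must decide for each block
$N$ whether it has a hypergeometric simple factor.

We claim that this holds if and only if there exist
\begin{itemize}
\item an equation~\eqref{eq:hyp} of order at most $\max(9,\rk N)$, whose parameters
have real parts in $[0,1)$,
\item an irreducible polynomial $\Pi(t,u)$ over $\C$, of degree between $1$ and $B$
in each variable, and
\item a nonzero horizontal map $X\colon N\to u^*\End H$ over the function field of
the curve $\Pi=0$.
\end{itemize}
Given such data, some simple factor of $N$ embeds into $u^*\End H$. Its solutions
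then lie in a tower, so it is hypergeometric by Theorem~\ref{thm:liouville}.
Conversely, take $H$ and $u$ from Lemma~\ref{lem:bound}. As $H$ is irreducible, the
sum of the simple factors of $u^*H$ is a submodule of $u^*\End H$. Let $X$ be the
sum of all the bracket-preserving isomorphisms from a simple factor of $N$ to a
simple factor of $u^*H$. It is nonzero. By uniqueness of these isomorphisms, it is
invariant under $\Gal(\K/\C(t,u))$. This proves the claim.

We now bound the size of $X$. Write $N$ and $\End H$ as systems, using the
companion matrix for~$H$. At a pole of a system, or at infinity, let $x$ be a local
parameter. The entries of a formal fundamental matrix and of its inverse are finite
sums of terms $e^{q}x^\rho(\log x)^k\varphi$, where $q$ is a polynomial in a root
of $1/x$ and $\varphi$ is a power series in a root of~$x$. We may take
$\operatorname{Re}\rho\ge-c$ with $c$ computable. For $N$, this follows by
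computing formal solutions. For~$H$, the exponents of the solutions and of the
Wronskian at $0,1,\infty$ are explicit affine functions of the parameters, with
rational coefficients. So $c$ can be chosen uniformly in the parameters.

At each point of the curve $\Pi=0$, we have $X=Y_{\End H}(u)\,C\,Y_N^{-1}$, with a
constant matrix $C$ and with local fundamental matrices. Hence the poles of $X$ lie
above the finitely many points just considered. Their total multiplicity has a
computable bound. Write an entry $\xi$ of $X$ as
$\sum_{i<\deg_u\Pi}r_i(t)u^i$. The traces to $\C(t)$ of the $\xi u^j$ and of the
$u^{i+j}$ have bounded degrees. By Cramer's rule, the degrees of the $r_i$ have a
computable bound.

The existence of $(H,\Pi,X)$ is thus a first-order sentence in the real and
imaginary parts of finitely many unknowns, with real algebraic coefficients.
Tarski's algorithm~\cite{Tar} decides it. When the sentence is true, it has a
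solution in algebraic numbers, which can be computed. The corresponding $H$, with
all the conjugates of~$u$, are the required output for the block~$N$.
\end{proof}

\subsection{Simple walks in dimension $d$}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
Let $I(x)=\sum x^{2n}/n!^2$. The exponential generating functions corresponding to
$P_d$ and $Q_d$ are $I^d$ and $J=(I'/2x)^d$. Their Laplace transforms are
$y^{-1}P_d(1/y)$ and $y^{-1}Q_d(1/y)$.

The Bessel equation of $I$ has Galois group $SL_2$. So its $d$th symmetric power
$\mathcal B$ is irreducible of rank $d+1$. At $0$, it is regular, with a single
unipotent Jordan block. At infinity, it has the exponential parts $2jx$ for
$j=-d,-d+2,\dots,d$, each of multiplicity one. Let $\mathcal E$ be its middle
extension, that is, the unique simple submodule of $\mathcal B$ over the Weyl
algebra $\mathcal D=\C[x]\langle\partial_x\rangle$.

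\emph{Reduction to $P_d$.} The module $\mathcal E$ contains the sections with at
most logarithmic growth at $0$, among them $I^d$ and $x^{2d}J$. It is contained in
$\mathcal DJ$. Thus $I^d\in\mathcal DJ$ and $x^{2d}J\in\mathcal DI^d$. So each of
the two Laplace transforms is obtained from the other by applying a differential
operator, adding a polynomial, and taking primitives. It therefore suffices to
treat~$P_d$. The cases $d=1,2$ are classical, and $P_3$ is expressed through
complete elliptic integrals by Joyce~\cite{Jo}. From now on, let $d\ge4$.

\emph{The module.} Let $V$ be the Fourier transform of $\mathcal E$, viewed over
$\C(y)$. By the stationary phase formulas~\cite[Chap.~XII]{Ma}, it is irreducible
and regular of rank~$d$. Its local monodromy is a pseudo-reflection at each of the
$d+1$ points $2j$, and a single unipotent Jordan block at infinity. There are no
other singular points. The module $V$ is self-dual, because $\mathcal E$ is
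self-dual and invariant under $x\mapsto-x$.

The Jordan block shows that the identity component of the Galois group acts
irreducibly. An irreducible semisimple Lie algebra normalized by a
pseudo-reflection is $\mathfrak{sl}_d$, $\mathfrak{so}_d$ or
$\mathfrak{sp}_d$~\cite[Thm.~1.4]{Ka90}. By self-duality and the Jordan block, the
group over $\K$ is $Sp_d$ for even $d$ and $SO_d$ for odd~$d$. So $V$ has a single
simple factor~$\fs$. Its type is not $\mathfrak{sl}_2$ and has no outer
automorphism. It follows that $\sigma^*V\cong V$ over $\K$ for all
$\sigma\in\Sigma$.

\emph{Solutions at infinity.} The second Bessel solution is
$\tilde I=2I\log x-2x^2+O(x^4)$. The solutions of $\mathcal B$ are spanned by the
coefficients of $\varepsilon^0,\dots,\varepsilon^d$ in
\[
I^d\exp(\varepsilon\tilde I/I)=x^{2\varepsilon}\bigl(1+(d-2\varepsilon)x^2+\cdots\bigr).
\]
Integrate against $e^{-xy}$ along a Hankel contour, and divide by
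$(e^{4\pi i\varepsilon}-1)\Gamma(1+2\varepsilon)$. We obtain a basis
$w_0,\dots,w_{d-1}$ of solutions of $V$, with $w_0=y^{-1}P_d(1/y)$ and
\[
\sum_kw_k\varepsilon^k\equiv y^{-1-2\varepsilon}
\bigl(1+(d-2\varepsilon)(1+2\varepsilon)(2+2\varepsilon)y^{-2}+O(y^{-4})\bigr)
\pmod{\varepsilon^d}.
\]
In particular, $w_0$ generates $V$. The coefficient of $\varepsilon^2$ in the
logarithm of this sum is
\begin{equation}\label{eq:yukawa}
Y=\frac{w_2}{w_0}-\frac12\Bigl(\frac{w_1}{w_0}\Bigr)^2=4(d-3)\,y^{-2}+O(y^{-4}).
\end{equation}

\emph{The Hodge line.} Put $S=\sum_i(x_i+1/x_i)$. Then $w_0$ is the constant term
of $1/(y-S)$. For generic~$y$, the Laurent polynomial $y-S$ is nondegenerate, and
its Newton polytope has one interior lattice point. So a smooth toric
compactification of $\{S=y\}$ has geometric genus one~\cite{Kh}. Its holomorphic
top form is the residue of $(y-S)^{-1}\prod dx_i/x_i$. The torus $|x_i|=1$ bounds
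in the toric variety, so $w_0$ is a period of this form.

The form spans the smallest step of the Hodge filtration, which is a line. By the
decomposition of variations recalled in Section~\ref{sec:cores}, it generates an
irreducible module, which must be~$V$. Thus $w_0$ spans the smallest Hodge step
of~$V$. The isomorphisms $\sigma^*V\cong V$ therefore preserve the line spanned
by~$w_0$.

\emph{Conclusion.} Suppose that $P_d$ has a hypergeometric expression. By
Theorems~\ref{thm:liouville} and~\ref{thm:three}, $\fs$ has a core with at most
three singular points. Let $\phi$ be the map from the $y$-line to the core, and let
$e$ be its degree. Two points in one fibre of $\phi$ have local monodromies with
conjugate nontrivial powers in $\Aut(\fg)$. No power of a pseudo-reflection acts as
a regular unipotent element. So $\infty$ is alone in its fibre.

Let $\sigma\in\Sigma$ be induced by a small loop around $\phi(\infty)$. Then
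$\sigma(y)=\zeta y+O(1)$, with $\zeta$ a primitive $e$th root of unity. Since
$\sigma$ preserves the line of $w_0$, it transforms $[w_0:\dots:w_{d-1}]$ by an
element $\gamma\in PGL_d(\C)$. The power $\gamma^e$ is the monodromy at infinity,
which multiplies $\sum w_k\varepsilon^k$ by $e^{c\varepsilon}$ for some $c\ne0$. A
regular unipotent element has a unique $e$th root in $PGL_d$. So $\gamma$ is
multiplication by $e^{c\varepsilon/e}$, and $\sigma$ fixes~$Y$.

As $d\ne3$, equation~\eqref{eq:yukawa} gives $\zeta^2=1$, so that $e\le2$. The
$d+1\ge5$ finite singular points then have at least three images, all singular and
distinct from $\phi(\infty)$. The core thus has at least four singular points, a
contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ax} J.~Ax, On Schanuel's conjectures, \emph{Ann. of Math.} 93 (1971).
\bibitem{BH} F.~Beukers, G.~Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989).
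\bibitem{BCFN} D.~Blázquez-Sanz, G.~Casale, J.~Freitag, J.~Nagloo, A differential approach to Ax--Schanuel, I, arXiv:2102.03384.
\bibitem{BCHKP} A.~Bostan, F.~Chyzak, M.~van Hoeij, M.~Kauers, L.~Pech, Hypergeometric expressions for generating functions of walks with small steps in the quarter plane, \emph{European J. Combin.} 61 (2017).
\bibitem{BRS} A.~Bostan, T.~Rivoal, B.~Salvy, Minimization of differential equations and algebraic values of $E$-functions, \emph{Math. Comp.} 93 (2024).
\bibitem{BM} I.~Bouw, M.~Möller, Differential equations associated with nonarithmetic Fuchsian groups, \emph{J. London Math. Soc.} 81 (2010).
\bibitem{BL} M.~Bronstein, S.~Lafaille, Solutions of linear ordinary differential equations in terms of special functions, \emph{Proc. ISSAC 2002}.
\bibitem{CS} E.~Compoint, M.~F.~Singer, Computing Galois groups of completely reducible differential equations, \emph{J. Symbolic Comput.} 28 (1999).
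\bibitem{De} P.~Deligne, Un théorème de finitude pour la monodromie, in \emph{Discrete Groups in Geometry and Analysis}, Birkhäuser, 1987.
\bibitem{DR} T.~Dreyfus, T.~Rivoal, Representability of $G$-functions as rational functions in hypergeometric series, arXiv:2405.12568.
\bibitem{FH} T.~Fang, M.~van Hoeij, 2-descent for second order linear differential equations, \emph{Proc. ISSAC 2011}.
\bibitem{Fe} R.~Fedorov, Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles, \emph{Int. Math. Res. Not.} (2018).
\bibitem{FLQ} J.~Fresán, Y.~H.~J.~Lam, Y.~Qin, On Siegel's problem and Dwork's conjecture for $G$-functions, arXiv:2502.02147.
\bibitem{HK} M.~van Hoeij, V.~J.~Kunwar, Classifying (almost)-Belyi maps with five exceptional points, arXiv:1604.08158.
\bibitem{HSZ} M.~van Hoeij, D.~van Straten, W.~Zudilin, A hyperelliptic saga on a generating function of the squares of Legendre polynomials, arXiv:2306.04921.
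\bibitem{HY} M.~van Hoeij, Q.~Yuan, Finding all Bessel type solutions for linear differential equations with rational function coefficients, \emph{Proc. ISSAC 2010}.
\bibitem{Hr} E.~Hrushovski, Computing the Galois group of a linear differential equation, \emph{Banach Center Publ.} 58 (2002).
\bibitem{HI} E.~Hrushovski, M.~Itai, On model complete differential fields, \emph{Trans. Amer. Math. Soc.} 355 (2003).
\bibitem{IH} E.~Imamoglu, M.~van Hoeij, Computing hypergeometric solutions of second order linear differential equations using quotients of formal solutions and integral bases, \emph{J. Symbolic Comput.} 83 (2017).
\bibitem{Jo} G.~S.~Joyce, On the simple cubic lattice Green function, \emph{Philos. Trans. Roy. Soc. London A} 273 (1973).
\bibitem{Ka70} N.~M.~Katz, Nilpotent connections and the monodromy theorem, \emph{Publ. Math. IHÉS} 39 (1970).
\bibitem{Ka90} N.~M.~Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Stud. 124, 1990.
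\bibitem{Kh} A.~G.~Khovanskii, Newton polyhedra and the genus of complete intersections, \emph{Funct. Anal. Appl.} 12 (1978).
\bibitem{Kov} J.~Kovacic, An algorithm for solving second order linear homogeneous differential equations, \emph{J. Symbolic Comput.} 2 (1986).
\bibitem{Kra} D.~Krammer, An example of an arithmetic Fuchsian group, \emph{J. Reine Angew. Math.} 473 (1996).
\bibitem{Kri} R.~Krishnamoorthy, Correspondences without a core, \emph{Algebra Number Theory} 12 (2018).
\bibitem{LL} Y.~H.~J.~Lam, D.~Litt, Geometric local systems on the projective line minus four points, preprint, 2023.
\bibitem{MR} C.~Maclachlan, A.~W.~Reid, \emph{The Arithmetic of Hyperbolic 3-Manifolds}, Springer, 2003.
\bibitem{Ma} B.~Malgrange, \emph{Équations différentielles à coefficients polynomiaux}, Birkhäuser, 1991.
\bibitem{Me} J.-F.~Mestre, Familles de courbes hyperelliptiques à multiplications réelles, in \emph{Arithmetic Algebraic Geometry}, Birkhäuser, 1991.
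\bibitem{Mo} S.~Mochizuki, Correspondences on hyperbolic curves, \emph{J. Pure Appl. Algebra} 131 (1998).
\bibitem{PS} M.~van der Put, M.~F.~Singer, \emph{Galois Theory of Linear Differential Equations}, Springer, 2003.
\bibitem{Sch} W.~Schmid, Variation of Hodge structure: the singularities of the period mapping, \emph{Invent. Math.} 22 (1973).
\bibitem{Se} J.-P.~Serre, \emph{Algebraic Groups and Class Fields}, Springer, 1988.
\bibitem{Si81} M.~F.~Singer, Liouvillian solutions of $n$th order homogeneous linear differential equations, \emph{Amer. J. Math.} 103 (1981).
\bibitem{Si85} M.~F.~Singer, Solving homogeneous linear differential equations in terms of second order linear differential equations, \emph{Amer. J. Math.} 107 (1985).
\bibitem{Ta} K.~Takeuchi, Arithmetic triangle groups, \emph{J. Math. Soc. Japan} 29 (1977).
\bibitem{Tar} A.~Tarski, \emph{A Decision Method for Elementary Algebra and Geometry}, Univ. of California Press, 1951.
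\bibitem{Wi} E.~J.~Wilczynski, \emph{Projective Differential Geometry of Curves and Ruled Surfaces}, Teubner, 1906.
\end{thebibliography}

\end{document}
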